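\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{question}[subsection]{Question}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}\,}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\mass}{{\mathbf M}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Systolic constraint in nonnegative curvature]
{Systolic constraint modulo 2 in nonnegative curvature}
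\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Gromov's intersystolic inequalities hold modulo~2 on every
closed manifold of nonnegative sectional curvature, with constants
depending only on the dimension. This fails over the integers, by an
example of Gromov, and it fails modulo~2 without a curvature hypothesis,
by an example of Freedman. A lower bound on $\sec\cdot\diam^2$ suffices,
and the manifold may be arbitrarily collapsed.

The proof rests on a deformation theorem of Federer--Fleming type with a
bounded number of cells. It also gives a quantitative form of Gromov's
Betti number theorem: every $k$-dimensional homology class modulo~2
contains a cycle of volume at most $C\diam^k$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

For which Riemannian manifolds does small total volume force the
existence of small homologically nontrivial cycles? M.~Gromov found that
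over the integers even nonnegative curvature does not yield the expected
inequalities, and he conjectured that they hold for all metrics modulo~2
(see the introduction of \cite{Fr}). M.~Freedman \cite{Fr} disproved the
conjecture. In this paper we prove it for all manifolds of nonnegative
sectional curvature.

Throughout, $M$ is a closed connected Riemannian manifold of dimension
$n\ge2$. For a homology class $a$, let $\|a\|$ be the infimum of the
volumes of the cycles representing it. For a nonzero cohomology class
$u$, set
\[
\sys(u)=\inf\{\|a\| : u(a)\neq0\}.
\]
The $k$-systole $\sys_k$ is the infimum of $\|a\|$ over the nonzero
$k$-dimensional classes.

\begin{theorem}
\label{thm:mod2}
Let $M$ have nonnegative sectional curvature. Let
$u_1,\dots,u_p\in H^*(M,\Z_2)$ be classes of positive degree whose
product is the nonzero element of $H^n(M,\Z_2)$. Then
\[
\sys(u_1)\cdots\sys(u_p)\le C_n\vol(M),
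\]
where $C_n$ depends only on $n$.
\end{theorem}

In particular, by Poincar\'e duality, the systoles modulo~2 satisfy
\begin{equation}
\label{eq:pair}
\sys_k\,\sys_{n-k}\le C_n\vol(M)
\end{equation}
whenever $0<k<n$ and $H_k(M,\Z_2)\ne0$. M.~Katz and A.~Suciu
\cite[Remark~2.1]{KS} asked whether $\sys_2^{\,m}\le C\vol$ holds
modulo~2 on $\CC P^m$, and whether $\sys_1\sys_2\le C\vol$ holds
modulo~2 on $\R P^3$. For nonnegatively curved metrics, both are special
cases of Theorem~\ref{thm:mod2}.

We deduce the theorem from a more precise statement, valid over any
field $\F$. The volume of a chain with coefficients in $\F$ is counted
{\em without multiplicity}: every nonzero coefficient has norm~1. For
$\F=\Z_2$ this is the usual volume. For $\F=\Z_\ell$ it differs from the
usual one by a factor of at most $\ell/2$.

\begin{theorem}
\label{thm:main}
Suppose that $\sec(M)\cdot\diam(M)^2\ge-D^2$, where $D\ge1$. Then the
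following hold over every field, with $C=c_ne^{5nD}$ and $c_n$ depending
only on $n$.
\begin{itemize}
\item[(a)] For every nonzero $u\in H^k(M)$ and every $a\in H_m(M)$ with
$m\ge k$,
\[
\sys(u)\,\|u\cap a\|\le C\,\|a\|.
\]
\item[(b)] Every class $a\in H_k(M)$ satisfies $\|a\|\le C\diam(M)^k$.
\item[(c)] Every null-homologous $k$-cycle of volume $v$ bounds a chain
of volume at most $C\,(v\diam(M)+\diam(M)^{k+1})$.
\end{itemize}
\end{theorem}

The main idea is to deform all chains in $M$ onto a bounded number of
`cells', in such a way that each cell is used with a frequency inversely
proportional to its volume. Applied to the diagonal of $M\times M$, this
produces a cycle made of boundedly many products, none of them much
larger than $M$ itself.

Our starting point is Gromov's proof of his bound on Betti numbers
\cite{G1} (see also \cite{We} and \cite{Y}). There a ball is compressed
into smaller and smaller balls for as long as possible, the last one is
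covered by much smaller balls, and the process is repeated. Comparison
geometry bounds the number of repetitions. To extract volume estimates
from this scheme, we have to deal with two problems:
\begin{itemize}
\item[(i)] the compression passes through an unbounded number of scales,
and the isotopies used in \cite{G1} come with no Lipschitz bound;
\item[(ii)] in a collapsed manifold the cells have sides of very
different lengths, so that estimates by powers of the diameter cannot
recover the volume.
\end{itemize}
We solve (i) by compressing only along gradient flows of distance
functions from a fixed set of {\em remote} points. The flows at all
scales together then have Lipschitz constant less than~2. We solve (ii)
by a gluing lemma which keeps track of a separate weight for each cell.

\begin{remark}[Earlier uses of these tools]
The contracting property of gradient flows goes back to V.~Sharafutdinov
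\cite{Sh}, and was developed by G.~Perelman and A.~Petrunin (see
\cite{Pe}). It was applied to collapsing manifolds in \cite{KPT}. Such
flows yield Lipschitz contractions of sufficiently small balls
\cite{MY}, and control the Lipschitz homotopy type when the volume is
bounded below \cite{FMY}. The use of random cuts to deform chains is due
to H.~Federer and W.~Fleming \cite{FF}.
\end{remark}

Section~\ref{sec:versus} compares our theorem with the known cases of
systolic freedom. Section~\ref{sec:deform} introduces deformable sets
and proves the gluing lemma, with no reference to curvature.
Section~\ref{sec:proof} shows that a lower curvature bound makes $M$
deformable, and Section~\ref{sec:end} derives the two theorems above.
Section~\ref{sec:questions} lists some questions.

\section{Constraint versus freedom}
\label{sec:versus}

For stable systoles, defined by means of real cycles, the analogue of
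Theorem~\ref{thm:mod2} holds for all metrics, with a constant depending
on the topology \cite{G2}. For integer cycles such inequalities fail in
great generality \cite{BK}, \cite{KS}. Modulo~2, Freedman's metrics on
$S^1\times S^2$ and $S^2\times S^2$ violate \eqref{eq:pair}, and the
violation can be by a power of the volume even in bounded geometry
\cite{FH} (see also \cite{FL}). The closest positive result known to us
is due to H.~Alpert, A.~Balitskiy and L.~Guth \cite{ABG}. It concerns
$k=1$: in bounded local geometry,
$\sys_1\sys_{n-1}\le C_\varepsilon\vol^{1+\varepsilon}$ modulo~2.

Gromov's original example \cite{G3} shows that the coefficients in
Theorem~\ref{thm:mod2} cannot be replaced by $\Z$.

\begin{example}
\label{ex:gromov}
Let $q$ be an even integer and let $S^3(q)\subset\CC^2$ be the sphere of
radius $q$. Let $M_q\cong S^1\times S^3$ be the quotient of
$\R\times S^3(q)$ by the isometry
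\[
(t,z)\mapsto(t+1/q,\;e^{2\pi i/q}z).
\]
It is nonnegatively curved and has volume $2\pi^2q^2$. Every
noncontractible loop has length at least~1. The volume form of $S^3(q)$
is a calibration, so the integer 3-systole equals $2\pi^2q^3$. Thus
\eqref{eq:pair} fails over $\Z$ by a factor of at least $q$.

On the other hand, the isometry changes the sign of the function
$\operatorname{Re}(z_1^{q/2})$. Its zero set therefore descends to a
hypersurface representing the nonzero class in $H_3(M_q,\Z_2)$, and this
hypersurface has volume only $2\pi q^2$.
\end{example}

Theorem~\ref{thm:main} with $\F=\Q$ shows that this example is typical.
Under our curvature hypothesis, the expected inequalities do hold for
the {\em supports} of rationally nontrivial integer cycles. They can
fail for the cycles themselves only because of large multiplicities.

\section{Deforming chains onto boundedly many cells}
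\label{sec:deform}

Fix a field $\F$ with its discrete norm. No constant below depends on
$\F$. For a compact subset $Z$ of a closed Riemannian manifold $X$, let
$\Ch(Z)$ be the complex of flat chains over $\F$, supported in $Z$,
which have finite mass and boundary of finite mass. Such a chain $T$ is
an oriented rectifiable set with an $\F$-valued multiplicity \cite{W2}.
Its mass $\mass(T)$ is the Hausdorff measure of the set where the
multiplicity is nonzero. We use the following standard facts (see
\cite{Fl}, \cite{W1}, \cite{DH}, or \cite[4.2.26]{Fe} for
$\F=\Z_\ell$).

\begin{itemize}
\item[(C1)] The complex $\Ch(X)$ computes $H_*(X,\F)$, and $\|a\|$ is
the infimum of the masses of the cycles in the class $a$.
\item[(C2)] Lipschitz maps induce chain maps, and the mass of the image
is at most the integral of the Jacobian. Cartesian products of chains
obey the Leibniz rule and induce the cross product in homology.
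\item[(C3)] Let $f$ be a 1-Lipschitz function. For almost every $t$, the
restrictions $T^-$ and $T^+$ of $T$ to $\{f<t\}$ and $\{f>t\}$ belong to
$\Ch(X)$ and add up to $T$. The slice
$T^0=\partial(T^-)-(\partial T)^-$ belongs to $\Ch(\{f=t\})$, and
$\int\mass(T^0)\,dt\le\mass(T)$.
\end{itemize}

We shall deform chains in $M\times Y$ by acting on the first factor,
where $Y$ is either a point or a second copy of $M$. Let $Z,Z'\subset M$
be compact. A {\em random operator} from $Z$ to $Z'$ is a linear rule
$A:\Ch(Z\times Y)\to\Ch(Z'\times Y)$, given for both choices of $Y$,
which depends on finitely many independent, uniformly distributed real
parameters and satisfies
\begin{equation}
\label{eq:prod}
A(e\times S)=(Ae)\times S\qquad
\text{for } e\in\Ch(Z),\ S\in\Ch(Y).
\end{equation}
For any given chains, the operator need only be defined, and identities
need only hold, almost surely. Examples are push-forwards by Lipschitz
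maps of the first factor, the prism operators of Lipschitz homotopies of
that factor, and the operators $T\mapsto T^-,T^+,T^0$ for a function on
$M$ and a random level $t$. All our operators are sums of composites of
these.

The norm $\|A\|$ is the least $c$ such that
$\E\mass(AT)\le c\,\mass(T)$ for all $T$. Whenever we compose operators,
their parameters are independent, so that $\|AB\|\le\|A\|\,\|B\|$. (One
may read $\E$ as an iterated upper integral, with the parameters used
last integrated first. Then no question of measurability arises.)

\begin{definition}
\label{def:deformable}
Let $Z\subset Z'$, $C\ge1$ and $r>0$. We say that $Z$ is
{\em $(C,r)$-deformable in $Z'$} if there are random operators $P$ and
$H$ from $Z$ to $Z'$, of degrees 0 and 1 and with common parameters,
having the following two properties.
\begin{itemize}
\item[(D1)] $T-PT=\partial HT+H\partial T$, with $\|P\|\le C$ and
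$\|H\|\le Cr$.
\item[(D2)] $PT=\sum_i e_i\times L_iT$, with at most $C$ summands. Here
$e_i$ is a random $k_i$-chain in $Z'$ which is the same for all $T$ and
$Y$, and $L_iT$ is a random chain in $Y$. Moreover, there are numbers
$0<w_i\le Cr^{k_i}$ such that
\[
\E\mass(e_i)\le w_i,\qquad \E\mass(L_iT)\le\frac{C}{w_i}\,\mass(T).
\]
\end{itemize}
We call the $e_i$ {\em cells} and the $w_i$ their {\em weights}.
\end{definition}

By (D1), $P$ is a chain map. We may assume that $k_i\le n$, since chains
of higher dimension in $M$ vanish. Deformability persists when $C$, $r$
or $Z'$ is enlarged.

\begin{example}
\label{ex:point}
A point is $(1,r)$-deformable in itself, with $P=\id$, $H=0$, and one
cell of weight~1. The case to keep in mind is a flat rectangular torus
with sides 1 and $\varepsilon$. Its four cells have weights
$1,1,\varepsilon,\varepsilon$, and a curve of length $l$ is deformed
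onto the short circle with probability at most $l/\varepsilon$.
\end{example}

Call a Lipschitz homotopy $h:[0,1]\times Z\to Z'$ {\em $r$-gentle} if
$h_0$ is the inclusion, every $h_t$ is 2-Lipschitz, and every path
$t\mapsto h_t(x)$ has speed at most $400r$.

\begin{lemma}[Homotopy Lemma]
\label{lem:homotopy}
Let $h:[0,1]\times Z\to Z'$ be $r$-gentle. If $h_1(Z)$ lies in a set
which is $(C,r)$-deformable in $Z'$, then $Z$ is
$(2^n(C+400),r)$-deformable in $Z'$.
\end{lemma}

\begin{proof}
Put $JT=(h_1\times\id)_\#T$ and $\Pi T=(h\times\id)_\#([0,1]\times T)$,
so that $JT-T=\partial\Pi T+\Pi\partial T$. On any tangent plane,
$h_t\times\id$ has Jacobian at most $2^n$. Hence $\|J\|\le2^n$ and
$\|\Pi\|\le400\cdot2^nr$. If $P$ and $H$ are the given operators, then
$PJ$ and $HJ-\Pi$ satisfy (D1) and (D2), with the same cells and
weights.
\end{proof}

We write $|xy|$ for the distance in $M$, and $B(p,r)$ for the closed
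ball.

\begin{lemma}[Gluing Lemma]
\label{lem:glue}
Let $Z$ be covered by balls $B(y_j,\rho)$, $1\le j\le N$, and put
$R_a=2\cdot102^a\rho$. Assume that
\begin{itemize}
\item[(a)] for all $j$ and all $0\le a\le n$, the ball $B(y_j,R_a)$ is
$(C,R_a)$-deformable in $B(y_j,100R_a)$;
\item[(b)] each of the balls $B(y_j,R_{n+1})$ meets at most $\mu$ of
them, itself included.
\end{itemize}
Then $Z$ is $(cN,\rho)$-deformable in $\bigcup_jB(y_j,R_{n+1})$, where
$c$ depends only on $n$, $C$ and $\mu$.
\end{lemma}

\begin{proof}
In this proof $c$ denotes various constants depending only on $n$, $C$
and $\mu$. We cut a chain into pieces indexed by the faces of a cube,
deform the pieces $n+1$ times, and add them up again.

{\em Step 1: the complex of pieces.} Let $I$ be the chain complex of an
interval, with vertices $[-]$, $[+]$ and edge $[0]$, where
$\partial[0]=[+]-[-]$. The complex $I^{\otimes N}$ has as a basis the
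faces $\sigma\in\{-,0,+\}^N$ of a cube. The dimension $|\sigma|$ is the
number of zero entries. Let $\Sigma$ be the set of faces of dimension at
most $n$ having at least one entry equal to $-$. It is closed under
passing to faces. For $\sigma\in\Sigma$ and $0\le a\le n+1$, put
\[
U_\sigma^a=\bigcap_{j:\,\sigma_j\ne+}B(y_j,R_a).
\]
If $\tau$ is a face of $\sigma$, then $U^a_\sigma\subset U^a_\tau$.
Therefore
\[
\K_a=\bigoplus_{\sigma\in\Sigma}\sigma\otimes\Ch(U^a_\sigma\times Y)
\]
is a subcomplex of $I^{\otimes N}\otimes\Ch(M\times Y)$, whose
differential we denote by $d$. We have $\K_a\subset\K_{a+1}$, and by (b)
at most $3^\mu N$ summands are nonzero. We measure elements of $\K_a$,
and norms of operators, by
\[
\mass\Bigl(\sum\sigma\otimes T_\sigma\Bigr)
=\sum\rho^{|\sigma|}\,\mass(T_\sigma).
\]
The augmentation $\epsilon$, which sends $\sum\sigma\otimes T_\sigma$ to
$\sum_{|\sigma|=0}T_\sigma$, is a chain map of norm at most~1.

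{\em Step 2: cutting.} Choose $t_1,\dots,t_N$ independently and
uniformly in $(\rho,2\rho)$. Cutting along the sphere $|y_jx|=t_j$ as in
(C3) gives a chain map
\[
T\mapsto[-]\otimes T^-+[+]\otimes T^++[0]\otimes T^0 .
\]
Applying these $N$ maps in succession to $T\in\Ch(Z\times Y)$, we obtain
a chain map $\Delta T=\sum\sigma\otimes T_\sigma$ with
$\epsilon\Delta T=T$ and
$\E\mass(T_\sigma)\le\rho^{-|\sigma|}\mass(T)$.

If $\sigma$ has no entry $-$, then $T_\sigma=0$, since the balls
$B(y_j,\rho)$ cover $Z$. If $|\sigma|>n$, then $T_\sigma=0$ almost
surely. Indeed, the image of a Lipschitz map $M\to\R^{n+1}$ has measure
zero, so almost surely no $n+1$ of the spheres have a common point. For
$\sigma\in\Sigma$, the chain $T_\sigma$ is supported in
$U^0_\sigma\times Y$. Thus $\Delta$ takes values in $\K_0$, and
$\|\Delta\|\le3^\mu N$.

{\em Step 3: deforming the pieces.} Fix $a\le n$. For each $\sigma$ with
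$U^a_\sigma\ne\emptyset$, choose $j$ with $\sigma_j\ne+$, and let
$P_\sigma,H_\sigma$ be the operators which (a) provides for
$B(y_j,R_a)$, with new independent parameters. If $\sigma_l\ne+$ then
$|y_jy_l|\le2R_a$. Hence $B(y_j,100R_a)\subset U^{a+1}_\sigma$, and we
may define operators $\K_a\to\K_{a+1}$ by
\[
G_a(\sigma\otimes T)=(-1)^{|\sigma|}\sigma\otimes H_\sigma T,\qquad
\Phi_a=\id-dG_a-G_ad .
\]
The second is a chain map. Writing
$\partial\sigma=\sum_\tau[\sigma:\tau]\,\tau$ and using (D1), we find
that $\Phi_a=P_a+Q_a$, where
\begin{align*}
P_a(\sigma\otimes T)&=\sigma\otimes P_\sigma T,\\
Q_a(\sigma\otimes T)&=(-1)^{|\sigma|}\sum_\tau[\sigma:\tau]\,
\tau\otimes(H_\tau-H_\sigma)T .
\end{align*}
Clearly $\|G_a\|\le c\rho$ and $\|P_a\|\le c$. Also $\|Q_a\|\le c$,
because the factor $c\rho$ contributed by $H_\tau-H_\sigma$ is offset by
the passage from $\rho^{|\sigma|}$ to $\rho^{|\sigma|-1}$. Now set
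\[
P=\epsilon\,\Phi_n\cdots\Phi_0\,\Delta,\qquad
H=\sum_{a=0}^n\epsilon\,G_a\Phi_{a-1}\cdots\Phi_0\,\Delta .
\]
A telescoping sum gives $T-PT=\partial HT+H\partial T$, and we have
$\|P\|\le cN$ and $\|H\|\le cN\rho$. This is (D1).

{\em Step 4: the cells.} Each $Q_a$ lowers $|\sigma|$ by one, so
$Q_n\cdots Q_0=0$. Consequently
\[
P=\sum_{a=0}^n\epsilon\,Q_n\cdots Q_{a+1}\,P_a\,
\Phi_{a-1}\cdots\Phi_0\,\Delta .
\]
Consider the $a$-th summand. Let $T'_\sigma$ be the $\sigma$-component
of $\Phi_{a-1}\cdots\Phi_0\Delta T$, so that
$\E\mass(T'_\sigma)\le cN\rho^{-|\sigma|}\mass(T)$. The chain
$P_\sigma T'_\sigma$ is a sum of at most $C$ terms $e\times LT'_\sigma$,
where $e$ is a cell of some dimension $k$ and weight $w\le CR_a^k$. By
\eqref{eq:prod}, such a term contributes $e'\times LT'_\sigma$ to $PT$,
where
\[
e'=\epsilon\,Q_n\cdots Q_{a+1}(\sigma\otimes e).
\]
The chain $e'$ has dimension $k+|\sigma|$ and does not depend on $T$.
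Its expected mass is at most $w'=c\rho^{|\sigma|}w$, which we take as
its weight. Then $w'\le c\rho^{k+|\sigma|}$, and
\[
\E\mass(LT'_\sigma)\le\frac Cw\,cN\rho^{-|\sigma|}\,\mass(T)
\le\frac{cN}{w'}\,\mass(T).
\]
There are at most $(n+1)3^\mu NC$ terms in all. This is (D2).
\end{proof}

\section{Proof of the deformation theorem}
\label{sec:proof}

In this section $\sec(M)\ge-1$, and $c_n$ denotes various constants
depending only on $n$.

\begin{theorem}
\label{thm:deform}
If $\diam(M)=D\ge1$, then $M$ is $(c_ne^{(n-1)D},1)$-deformable in
itself.
\end{theorem}

Recall that a function $f$ is {\em $\lambda$-concave} if
$f(\gamma(t))-\lambda t^2/2$ is concave along every unit speed geodesic
$\gamma$ in its domain. This property passes to minima. By Hessian
comparison, for $0<a\le1$ the distance from a point is $(2/a)$-concave
on the set where it is at least $a$.

A 1-Lipschitz $\lambda$-concave function has a gradient flow in forward
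time, with the following properties \cite[Sections 1.3 and 2]{Pe}. A
gradient curve has speed $|\nabla f|\le1$, and $f$ increases along it at
the rate $|\nabla f|^2$. The number $|\nabla f|$ is at least the
derivative of $f$ in any unit direction. In time $t$, the distance
between two gradient curves grows by a factor of at most $e^{\lambda t}$,
provided the minimizing geodesics between them stay in the domain.

The next definition is a variant of Gromov's sequences of critical
points \cite{G1}.

\begin{definition}
\label{def:frame}
A {\em frame of length $d\ge1$} for the ball $B(p,r)$ is a sequence of
points $x_1,\dots,x_d$ such that, for every $y\in B(p,100r)$, the
distances $\ell_i=|yx_i|$ satisfy
\begin{itemize}
\item[(F1)] $\ell_1\le1/10$, \ $\ell_{i+1}\le\ell_i/10$ for $i<d$, \ and
$\ell_d\ge10^4r$;
\item[(F2)] $|x_ix_j|\ge\ell_i-\ell_j/4$ for $i<j$.
\end{itemize}
\end{definition}

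\begin{lemma}
\label{lem:length}
A frame has length at most $3^n$.
\end{lemma}

\begin{proof}
Take $y=p$, and let $v_i$ be the initial unit vector of a minimizing
geodesic from $p$ to $x_i$. Let $i<j$. Along the geodesic to $x_j$, the
distance from $x_i$ is at least $0.9\,\ell_i$, and its initial
derivative is at most $-\langle v_i,v_j\rangle$. Hence
\[
|x_ix_j|\le\ell_i-\ell_j\langle v_i,v_j\rangle
+\frac{\ell_j^2}{0.9\,\ell_i}.
\]
By (F1) and (F2), $\langle v_i,v_j\rangle\le\frac14+\frac19<\frac12$.
The balls of radius $1/2$ about the $v_i$ in $T_pM$ are therefore
disjoint, and they lie in a ball of radius $3/2$.
\end{proof}

\begin{lemma}[Compression Lemma]
\label{lem:compress}
Suppose that $B(p,r)$ has a frame of length $d$. Then there is an
$r$-gentle homotopy $h:[0,1]\times B(p,r)\to B(p,100r)$ such that one of
the following holds:
\begin{itemize}
\item[(a)] $h_1$ is constant;
\item[(b)] the image of $h_1$ lies in a ball $B(q,s)$ with $0<s\le r$
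and $|pq|\le2r$, and every ball $B(y,r')$ with $y\in B(q,s)$ and
$r'\le10^{-6}s$ has a frame of length $d+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_d$ be the frame. For $y\in B(p,2r)$, put
\[
f_y(x)=\min_i\bigl(|x_ix|-|x_iy|\bigr).
\]
This function is 1-Lipschitz and vanishes at $y$. By (F1), it is
$\lambda$-concave on $B(p,100r)$ with $\lambda=2\cdot10^{-4}/r$. The
essential point is that the same $\lambda$ will serve at all scales.

We construct a sequence of balls $B(q,s)$ with $s\le r$ and
$|pq|\le2(r-s)$, beginning with $B(p,r)$. Given such a ball, call
$y\in B(q,s)$ {\em good} if
\begin{equation}
\label{eq:good}
f_y(x)\le-\tfrac18|xy|\qquad\text{whenever }\
\tfrac1{16}s\le|xy|\le20s .
\end{equation}

Suppose that there is a good point $y$. We claim that in time $200s$ the
gradient flow of $f_y$ carries $B(q,s)$ into $B(y,s/2)$, without leaving
$B(y,20s)$. Let $x$ lie in the annulus of \eqref{eq:good}. By
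$\lambda$-concavity along a minimizing geodesic from $x$ to $y$,
\[
|\nabla f_y|(x)\ge\frac{-f_y(x)}{|xy|}-\frac{\lambda|xy|}2
\ge\frac18-\frac{20}{10^4}>\frac1{10}.
\]
A gradient curve starting in $B(q,s)\subset B(y,2s)$ has $f_y\ge-2s$ at
all times. It cannot reach the sphere $|xy|=20s$, on which
$f_y\le-5s/2$. In the annulus, $f_y$ is negative and increases at a rate
of at least $1/100$. So the curve meets $B(y,s/16)$ by the time $200s$.
From that moment on $f_y\ge-s/16$, which by \eqref{eq:good} forces
$|xy|\le s/2$. This proves the claim. We now replace $B(q,s)$ by
$B(y,s/2)$, noting that $|py|\le2(r-s/2)$, and continue.

The concatenation of all these flows lasts for a total time of at most
$200(r+r/2+\cdots)=400r$. At each stage, a minimizing geodesic between
two of the curves lies in $B(y,40s)\subset B(p,100r)$. All the resulting
maps are therefore Lipschitz with constant $e^{400r\lambda}<2$. After a
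linear change of time we obtain an $r$-gentle homotopy. If the process
never stops, all the curves converge to one point, and (a) holds.

Otherwise we arrive at a ball $B(q,s)$ with no good point. Let
$y\in B(q,s)$ and $r'\le10^{-6}s$. There is a point $x_{d+1}$ with
$s/16\le|yx_{d+1}|\le20s$ and
\[
|x_ix_{d+1}|>|x_iy|-\tfrac18|yx_{d+1}|\qquad\text{for all }i\le d .
\]
We check that $x_1,\dots,x_{d+1}$ is a frame for $B(y,r')$. Let
$y'\in B(y,100r')$ and $\ell_i=|y'x_i|$. Since $y'\in B(p,100r)$, the
conditions which involve only $x_1,\dots,x_d$ hold. Since
$|yy'|\le10^{-4}s$, we have
\[
10^4r'\le s/17\le\ell_{d+1}\le21s\le\ell_d/10
\]
and, for $i\le d$,
\[
|x_ix_{d+1}|\ge\ell_i-\tfrac18\ell_{d+1}-2\cdot10^{-4}s
\ge\ell_i-\tfrac14\ell_{d+1}.
\]
Thus (b) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deform}]
We first show that every ball $B(p,r)$ with a frame is
$(c_n,r)$-deformable in $B(p,100r)$. We use descending induction on the
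length $d$ of the frame. By Lemma~\ref{lem:length}, there is nothing to
prove for $d>3^n$, and the constant is increased at most $3^n$ times.

Apply Lemma~\ref{lem:compress}. In case (a), we conclude by
Example~\ref{ex:point} and Lemma~\ref{lem:homotopy}. In case (b), define
$\rho$ by $2\cdot102^{n+1}\rho=10^{-6}s$, and let $y_1,\dots,y_N$ be a
maximal $\rho$-separated subset of $B(q,s)$. As $s\le1$, the
Bishop--Gromov inequality gives $N\le c_n$. The balls $B(y_j,R_a)$ have
frames of length $d+1$, so the inductive hypothesis applies to them. By
Lemma~\ref{lem:glue} with $\mu=N$, the ball $B(q,s)$ is
$(c_n,\rho)$-deformable in $B(q,2s)\subset B(p,100r)$. Since $\rho\le r$,
Lemma~\ref{lem:homotopy} completes the induction.

Next, every ball $B(p,r)$ with $r\le10^{-6}$ has a frame of length~1,
consisting of any point at distance $1/20$ from $p$. Define $\rho$ by
$2\cdot102^{n+1}\rho=10^{-6}$, and apply Lemma~\ref{lem:glue} to a
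maximal $\rho$-separated subset of $M$. The Bishop--Gromov inequality
gives $\mu\le c_n$ and $N\le c_ne^{(n-1)D}$.
\end{proof}

\section{From the deformation theorem to systoles}
\label{sec:end}

We need one more elementary fact about chains.

\begin{lemma}
\label{lem:cross}
The cross product $\Ch(M)\otimes_\F\Ch(M)\to\Ch(M\times M)$ is
injective.
\end{lemma}

\begin{proof}
Suppose that $\sum e_i\times S_i=0$, where all terms have dimension $m$
and the $e_i$ are linearly independent. For each $k$, choose a countable
union $E_k$ of disjoint Borel pieces of oriented $C^1$ submanifolds of
dimension $k$, carrying all the $k$-dimensional chains among the $e_i$
and $S_i$. The sets $E_k\times E_{m-k}$ intersect one another in sets of
$m$-dimensional measure zero, and on each of them the Hausdorff measure
is the product measure. Let $\theta_i$ be the multiplicity of $S_i$. By
Fubini's theorem, for each $k$ and almost every $y\in E_{m-k}$,
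\[
\sum_{\dim e_i=k}\theta_i(y)\,e_i=0 .
\]
Hence every $S_i$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All three statements are scale invariant, so we may assume that
$\diam(M)=D$ and $\sec(M)\ge-1$. By Theorem~\ref{thm:deform}, $M$ is
$(\Lambda,1)$-deformable with $\Lambda=c_ne^{(n-1)D}$.

For (b) and (c), let $Y$ be a point. For any chain $T$, the chain $PT$
is a linear combination of the cells. Since multiplicities are not
counted,
\[
\E\mass(PT)\le\sum w_i\le\Lambda^2 ,
\]
however large $T$ may be. A cycle $z$ is homologous to $Pz$, which
proves (b). If $z=\partial T$, then $z=\partial(PT+Hz)$, and the
expected mass of this filling is at most $\Lambda^2+\Lambda\mass(z)$.
This proves (c).

For (a), let $Y=M$. We may assume that $a\ne0$ and $\sys(u)>0$. Let $z$
be a cycle in the class $a$, and let $T$ be its image under the diagonal
map $\delta:M\to M\times M$. Then $0<\mass(T)\le2^{n/2}\mass(z)$. The
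random variable
\[
\sum_i\left(\frac{\mass(e_i)}{w_i}
+\frac{w_i\,\mass(L_iT)}{\Lambda\,\mass(T)}\right)
\]
has expectation at most $2\Lambda$. Fix values of the parameters for
which it is at most $3\Lambda$, and for which the identities in (D1) and
(D2) hold for $T$. Writing $S_i=L_iT$, we obtain a cycle
$\sum e_i\times S_i$ in the class $\delta_*a$, with at most $\Lambda$
summands, such that
\begin{equation}
\label{eq:key}
\mass(e_i)\,\mass(S_i)\le9\Lambda^3\,\mass(T)\qquad\text{for all }i.
\end{equation}

Call a $k$-dimensional cell {\em light} if
$\mass(e_i)<\sys(u)/\Lambda$. Any linear combination of light cells has
mass less than $\sys(u)$. If it is a cycle, then $u$ vanishes on it. We
can therefore choose a linear functional $\tilde u$ on $\Ch_k(M)$ which
agrees with $u$ on cycles and vanishes on all light cells. It is a
cocycle representing $u$. Put
\[
S=\sum_{\dim e_i=k}\tilde u(e_i)\,S_i .
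\]
By Lemma~\ref{lem:cross}, the tensor $\sum e_i\otimes S_i$ is a cycle.
Its class corresponds to $\delta_*a$ under the K\"unneth isomorphism.
Hence $S$ is a cycle in the class $(u\otimes\id)\,\delta_*a=\pm u\cap a$.
The light cells do not contribute to $S$, so \eqref{eq:key} gives
\[
\mass(S)\le\Lambda\cdot\frac{9\Lambda^3\,\mass(T)}{\sys(u)/\Lambda}
\le9\cdot2^{n/2}\Lambda^5\,\frac{\mass(z)}{\sys(u)} .
\]
Taking the infimum over $z$ proves (a).
\end{proof}

Theorem~\ref{thm:mod2} is the case $\F=\Z_2$, $D=1$, $a=[M]$ of the
following corollary.

\begin{cor}
\label{cor:product}
Let $M$ and $C$ be as in Theorem~\ref{thm:main}. If
$(u_1\cup\dots\cup u_p)(a)\ne0$, then
\[
\sys(u_1)\cdots\sys(u_p)\le C^{p-1}\,\|a\| .
\]
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main}(a) to $u_1,\dots,u_{p-1}$ in turn. We
obtain a class $b$ with
$\sys(u_1)\cdots\sys(u_{p-1})\,\|b\|\le C^{p-1}\|a\|$ and $u_p(b)\ne0$.
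By definition, $\sys(u_p)\le\|b\|$.
\end{proof}

The theorem controls all of the homology, and not just its smallest
classes. The next statement is an analogue of the transference
inequalities in the geometry of numbers.

\begin{cor}
\label{cor:bases}
Let $M$ and $C$ be as in Theorem~\ref{thm:main}. There are bases
$(a_i)$ of $H_k(M,\Z_2)$ and $(b_i)$ of $H_{n-k}(M,\Z_2)$, dual under
the intersection pairing, such that
$\|a_i\|\,\|b_i\|\le C\vol(M)$ for every $i$.
\end{cor}

\begin{proof}
Choose $a_i$ of least norm outside the span of $a_1,\dots,a_{i-1}$, and
let $(u_i)$ be the dual basis of $H^k(M,\Z_2)$. A class on which $u_i$
is nonzero lies outside that span, so $\sys(u_i)=\|a_i\|$. Now take
$b_i=u_i\cap[M]$ and apply Theorem~\ref{thm:main}(a).
\end{proof}

\section{Integer coefficients and Ricci curvature}
\label{sec:questions}

We have not decided the questions of \cite{KS} for unrestricted metrics.
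What Corollary~\ref{cor:product} says about them is that freedom
modulo~2 requires a large amount of negative curvature. If the ratio
$\sys(u_1)\cdots\sys(u_p)/\vol$ in Theorem~\ref{thm:mod2} exceeds a
large number $L$ for some metric, then for that metric
\[
\min\sec\cdot\diam^2\le-\varepsilon_n(\log L)^2 ,
\]
where $\varepsilon_n>0$ depends only on $n$.

Over the integers, our argument gives no bound on the coefficients
$\tilde u(e_i)$, and Example~\ref{ex:gromov} shows that none exists in
general. That example involves two different dimensions, which leaves
the following question.

\begin{question}
Does every nonnegatively curved metric of unit volume on $\CC P^m$
contain a homologically nontrivial {\em orientable} surface whose area
is bounded in terms of $m$ alone?
\end{question}

Curvature entered our proof through volume comparison and through the
concavity estimate for distance functions. Only the first of these
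survives under a lower Ricci curvature bound. Indeed,
Theorem~\ref{thm:deform} bounds the total Betti number by the number of
cells, and no such bound holds in positive Ricci curvature \cite{SY}.
This does not rule out the inequality itself.

\begin{question}
Does \eqref{eq:pair} hold modulo~2 for all closed manifolds of
nonnegative Ricci curvature?
\end{question}

\end{document}
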